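\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{assumption}[equation]{Standing Assumptions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pro}{\textup{pro-}}
\newcommand{\rcH}{\check{\widetilde{H}}{}}
\newcommand{\limone}{\varprojlim\nolimits^1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Coarse Alexander duality for pairs without uniform acyclicity}
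\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hruska--Stark--Tran proved an exactness theorem and a duality theorem for the deep \v{C}ech homology of a pair of uniformly acyclic complexes in a coarse $PD(n)$ space. We determine when the duality holds for an arbitrary pair of metric spaces. For a group of type $FP_{n-2}$ acting freely on a coarse $PD(n)$ space, we show that it holds exactly when the group is of type $FP$. Both properties are automatic if the group is virtually residually $p$ or satisfies the Atiyah conjecture. For such groups in dimension three, finite generation can therefore replace uniform acyclicity. The index $n-2$ is optimal for $n=3,4$.

As an application, every finitely generated subgroup of a linear or locally indicable $PD(3)$ group is of type $FP$, and every virtually RFRS $PD(3)$ group is virtually the fundamental group of a surface bundle over the circle.
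\end{abstract}

\maketitle

\section{Introduction}

Coarse Alexander duality, due to Kapovich--Kleiner \cite{KK}, computes the homology far away from a subset of a space $X$ that resembles $\R^n$ on a large scale. If $f\colon Z\to X$ is a coarse embedding, the complements of the $R$--neighborhoods of $fZ$ form an inverse sequence. Their homology groups form the \emph{deep homology pro-groups}, whose inverse limits are the \emph{deep \v{C}ech homology groups}.

Hruska--Stark--Tran \cite[Thms.~1.1 and~1.2]{HST} extended this theory to pairs. Let $Z_1\subseteq Z_0$ be uniformly acyclic complexes of bounded geometry, with $Z_1$ coarsely embedded in $Z_0$, and let $f$ be a coarse embedding of $Z_0$ in a coarse $PD(n)$ space. They prove that
\begin{equation}\label{eqn:Cech}
\cdots\to \check H^D_{n-k}(fZ_1^c,fZ_0^c)\to \rcH^D_{n-k-1}(fZ_0^c)\to \rcH^D_{n-k-1}(fZ_1^c)\to\cdots
\end{equation}
is exact, and is isomorphic to the compactly supported cohomology sequence of $(Z_0,Z_1)$. When $Z_0$ and $Z_1$ come from groups, their hypothesis requires both groups to be of type $FP$. This is often the very property that one would like to prove.

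Two forms of duality are known for arbitrary subsets. One is the approximate duality of \cite[Thm.~6.7]{KK}. The other, due to Banerjee--Okun \cite{BO}, identifies Roe's coarse cohomology $HX^*(Z)$ with a different homology theory of the complement. In this article we ask when the \v{C}ech groups themselves satisfy duality. Our first theorem makes no assumption on the pair. It includes the absolute case $Z_1=\varnothing$, in which the relative deep homology in degree $j$ is the reduced deep homology of $fZ_0^c$ in degree $j-1$.

\begin{thm}[Duality for arbitrary pairs]\label{thm:Pairs}
Let $X$ be a coarse $PD(n)$ space, let $Z_1$ be a subspace of a metric space $Z_0$, and let $f\colon Z_0\to X$ be a coarse embedding. For each $k$ there is an exact sequence
\[
0\to \limone \pro H^D_{n-k+1}(fZ_1^c,fZ_0^c)\to HX^k(Z_0,Z_1)\xrightarrow{\ \Phi\ }\check H^D_{n-k}(fZ_1^c,fZ_0^c)\to 0,
\]
and the maps $\Phi$ carry the coarse cohomology sequence of the pair to \eqref{eqn:Cech}. Moreover, the following hold.
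\begin{enumerate}
\item The map $\Phi$ is an isomorphism in degree $k$ if and only if $\pro H^D_{n-k+1}(fZ_1^c,fZ_0^c)$ is semistable. Otherwise its kernel is uncountable.
\item The deep homology pro-groups of the pair are all stable if and only if $HX^*(Z_0,Z_1)$ is countable.
\item If two of $HX^*(Z_0)$, $HX^*(Z_1)$, and $HX^*(Z_0,Z_1)$ are countable, then all the maps $\Phi$ are isomorphisms and \eqref{eqn:Cech} is exact.
\end{enumerate}
\end{thm}

Part~(3) contains the two theorems of \cite{HST}; see Remark~\ref{rem:HST}. Theorem~\ref{thm:Pairs} follows from the methods of \cite{KK} and standard facts about derived limits. Margolis \cite{Mar} has used cardinalities of derived limits in a similar way. The main work of this paper is to decide when the criterion holds for groups.

\subsection{Groups of type $FP_{n-2}$}

If $G$ acts freely and simplicially on $X$, we apply Theorem~\ref{thm:Pairs} to an orbit map $f\colon G\to X$. Here $HX^*(G)=H^*(G;\Z G)$.

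\begin{thm}[Duality detects finiteness]\label{thm:Converse}
Let $n\ge3$, and let $G$ be a group of type $FP_{n-2}$ acting freely and simplicially on a coarse $PD(n)$ space. The following are equivalent.
\begin{enumerate}
\item $G$ is of type $FP$.
\item $H^{n-1}(G;\Z G)$ is countable.
\item $\Phi$ is an isomorphism in every degree.
\item $\Phi\colon H^{n-1}(G;\Z G)\to\rcH^D_0(fG^c)$ is injective.
\end{enumerate}
\end{thm}

We say that $G$ has \emph{property} (N) if every system of homogeneous linear equations over $\Z G$ in finitely many unknowns has the same solutions as some finite subsystem. We call $G$ \emph{admissible} if some finite index subgroup has (N) or is residually $p$ for some prime $p$. Admissibility passes to subgroups. Finitely generated linear groups, locally indicable groups, and torsion-free groups satisfying the strong Atiyah conjecture are all admissible (Lemma~\ref{lem:Admissible}).

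\begin{thm}[Duality is automatic]\label{thm:Main}
Let $n\ge 3$, and let $G$ be an admissible group of type $FP_{n-2}$. If $G$ acts freely and simplicially on a coarse $PD(n)$ space, or is a subgroup of a $PD(n)$ group, then $G$ is of type $FP$.

Consequently, suppose an admissible group $G_0$ acts freely and simplicially on a coarse $PD(n)$ space, and $G_1\le G_0$ are both of type $FP_{n-2}$. Then \eqref{eqn:Cech} is exact for the pair $(G_0,G_1)$, and all the maps $\Phi$ are isomorphisms.
\end{thm}

For $n=3$ the only finiteness hypothesis is finite generation. With $FP_{n-1}$ in place of $FP_{n-2}$, the first assertion follows from Strebel's dimension bound \cite{Str}. Smaller indices were known to suffice for normal subgroups with a Poincar\'e duality quotient \cite[Thm.~1.19]{Hil02}. Jaikin-Zapirain--Linton \cite[\S3]{JZL} obtain a similar gain of one degree from the vanishing of a top $L^2$--Betti number. We assume neither normality nor any such vanishing.

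\subsection{Applications to $PD(3)$ groups}

Kapovich--Kleiner conjecture that a finitely generated group acting freely, simplicially, and not cocompactly on a coarse $PD(3)$ space is finitely presented (see the introduction to the first arXiv version of \cite{KK}). Hillman \cite[Question~11]{Hil16} asks whether $PD(3)$ groups are \emph{almost coherent}, meaning that their finitely generated subgroups are of type $FP_2$. Theorem~\ref{thm:Main} gives a partial answer to each.

\begin{cor}\label{cor:PD3}\leavevmode
\begin{enumerate}
\item Every finitely generated subgroup of an admissible $PD(3)$ group is of type $FP$.
\item The conjecture of Kapovich--Kleiner holds for virtually RFRS groups.
\item Every virtually RFRS $PD(3)$ group has a finite index subgroup that is the fundamental group of a surface bundle over the circle.
\end{enumerate}
\end{cor}

Part~(3) was known under the additional assumption that the $L^2$--Betti numbers vanish; see \cite{Kie,FIK}. Parts (2) and~(3) combine Theorem~\ref{thm:Main} with work of Kielak \cite{Kie}, Fisher \cite{Fis}, and Fisher--Linton--S\'anchez-Peralta \cite{FLS}.

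\subsection{Sharpness and remaining questions}

One might hope that the theorems of \cite{HST} need no hypothesis at all. This is false, even for groups.

\begin{thm}\label{thm:Sharp}\leavevmode
\begin{enumerate}
\item Let $n\ge2$ and $m=\lfloor n/2\rfloor$. There are admissible groups $G_1\le G_0$ of type $FP_{m-1}$ acting freely and simplicially on a coarse $PD(n)$ space such that \eqref{eqn:Cech} is not exact. Each group separately satisfies duality, although $G_1$ is not of type $FP$.
\item There is a coarse embedding of a finitely generated admissible group in a coarse $PD(3)$ space for which $\Phi$ is not injective.
\item Every finitely generated group of homological dimension one acts freely and simplicially on a coarse $PD(3)$ space.
\end{enumerate}
\end{thm}

By~(1), the index $n-2$ in Theorems \ref{thm:Converse} and~\ref{thm:Main} is optimal for $n=3,4$. By~(2), the action in Theorem~\ref{thm:Main} cannot be weakened to a coarse embedding.

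We leave two questions open. For $n\ge5$ we only show that the optimal index lies between $\lfloor n/2\rfloor$ and $n-2$. We also do not know whether admissibility can be dropped from Theorem~\ref{thm:Main}. By~(3), dropping it for $n=3$ would show that finitely generated groups of homological dimension one are of type $FP$, and hence free by Stallings' theorem. That statement is known under the Atiyah conjecture \cite{KLL} and is, to our knowledge, open in general.

\subsection{Organization of the paper}

Section~\ref{sec:Towers} recalls facts about inverse sequences, and Section~\ref{sec:Pairs} proves Theorem~\ref{thm:Pairs}. Section~\ref{sec:Groups} translates semistability into algebra. Section~\ref{sec:Cuts} establishes an accessibility property of the complement of an orbit, which is used in Section~\ref{sec:Finiteness} to prove Theorems \ref{thm:Converse} and~\ref{thm:Main}. Theorem~\ref{thm:Sharp} is proved in Section~\ref{sec:Examples} and Corollary~\ref{cor:PD3} in Section~\ref{sec:RFRS}.

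\section{Semistability of inverse sequences}\label{sec:Towers}

An inverse sequence $(A_r)$ of abelian groups is \emph{semistable} if, for each $r$, the images of the maps $A_s\to A_r$ are eventually constant. It is \emph{stable} if it is pro-isomorphic to a constant sequence. These properties, and the functors $\varprojlim$ and $\limone$, are invariant under pro-isomorphism \cite[Chap.~11]{Geo}. Pro-(abelian groups) form an abelian category in which levelwise exact sequences are exact, so the five lemma applies to them.

For an inverse sequence $(B_r)$ of cochain complexes with surjective bonding maps, we have Milnor's exact sequence \cite[Thm.~3.5.8]{Wei}
\begin{equation}\label{eqn:Milnor}
0\to\limone H^{k-1}(B_r)\to H^k(\varprojlim B_r)\to\varprojlim H^k(B_r)\to0 .
\end{equation}

\begin{lem}\label{lem:Gray}
Let $(A_r)$ be an inverse sequence of countable abelian groups.
\begin{enumerate}
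\item $\limone A_r$ is zero if $(A_r)$ is semistable and is uncountable otherwise.
\item $(A_r)$ is stable if and only if $\varprojlim A_r$ and $\limone A_r$ are countable.
\end{enumerate}
\end{lem}

\begin{proof}
Part~(1) is Gray's theorem \cite{Gra,MM}. A stable sequence is semistable, and its limit embeds in some $A_r$. Conversely, if $\limone A_r$ is countable, then $(A_r)$ is pro-isomorphic to its sequence of eventual images, whose bonding maps are onto. If infinitely many of these maps had a kernel, the limit would be uncountable.
\end{proof}

\section{Coarse Alexander duality for arbitrary pairs}\label{sec:Pairs}

Coefficients are integral unless indicated. A \emph{metric simplicial complex} is connected and locally finite, with edges of length one. It has \emph{bounded geometry} if its vertex degrees are bounded. It is \emph{uniformly acyclic} if each reduced cycle bounds in a neighborhood of its support whose radius depends only on the diameter of that support. We write $N_R(K)$ for the $R$--fold closed star of a subcomplex $K$.

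\begin{defn}[\cite{KK}]
A \emph{coarse $PD(n)$ space} is a uniformly acyclic metric simplicial complex $X$ of bounded geometry with mutually inverse chain homotopy equivalences $\bar P\colon C_{n-\circ}(X)\to C_c^\circ(X)$ and $P\colon C_c^\circ(X)\to C_{n-\circ}(X)$, where the maps and the homotopies move supports a bounded distance.
\end{defn}

Uniformly acyclic triangulated $n$--manifolds of bounded geometry are examples \cite[Lem.~6.2]{KK}.

Given $f\colon Z_0\to X$ and $Z_1\subseteq Z_0$, let $K_i$ be the smallest subcomplex containing $fZ_i$, and put $Y_i^R=\overline{X\setminus N_R(K_i)}$. Following \cite{HST}, set
\[
\pro H_j^D(fZ_1^c,fZ_0^c)=\bigl(H_j(Y_1^R,Y_0^R)\bigr)_R ,
\]
and let $\check H^D_j(fZ_1^c,fZ_0^c)$ be its inverse limit. The reduced absolute groups are defined from $\widetilde H_j(Y_i^R)\cong H_{j+1}(X,Y_i^R)$, where $\widetilde H_{-1}(\varnothing)=\Z$. All terms of these inverse sequences are countable.

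For a metric space $Z$, let $\Delta_k(Z)$ be the free abelian group on $Z^{k+1}$, with the usual boundary map. The tuples of diameter at most $r$ span a subcomplex $\Delta^r_\circ(Z)$. Let $B_r^\circ(Z)$ be the complex of boundedly supported cochains on $\Delta_\circ^r(Z)$. Let $B^\circ_r(Z_0,Z_1)$ be the kernel of the surjection $B^\circ_r(Z_0)\to B_r^\circ(Z_1)$. Roe's coarse cohomology \cite{Roe} is
\[
HX^k(Z_0,Z_1)=H^k\bigl(\varprojlim B_r^\circ(Z_0,Z_1)\bigr).
\]
We write $\cH^k(Z_0,Z_1)$ for the inverse sequence $\bigl(H^k B^\circ_r(Z_0,Z_1)\bigr)_r$.

Suppose $f\colon Z\to X$ is a coarse embedding and $K$ is the smallest subcomplex containing $fZ$. Filter $\Delta_\circ(Z)$ by the $\Delta^r_\circ(Z)$ and $C_\circ(X)$ by the $C_\circ(N_R K)$. We use $f$ to measure supports of tuples in $X$. A homomorphism between any two of these complexes is \emph{local} if, on each stage of the filtration, it moves supports a bounded distance. Since $f$ is a coarse embedding, a local map carries each stage into some stage, and its dual preserves boundedness of supports.

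\begin{lem}\label{lem:Compare}
Let $X$ be a finite dimensional, uniformly acyclic metric simplicial complex, and let $f\colon Z\to X$ be a coarse embedding with $Z\neq\varnothing$. There is a local, augmentation preserving chain map $f_\#\colon\Delta_\circ(Z)\to C_\circ(X)$. Any such map induces a pro-isomorphism $\bigl(H_c^k(N_RK)\bigr)_R\to\cH^k(Z)$.
\end{lem}

\begin{proof}
Send $z\in Z$ to a vertex nearest to $f(z)$. Inductively, for a tuple $\sigma$, let $f_\#\sigma$ be a filling of $f_\#\partial\sigma$ in as small a neighborhood of $f(\sigma)$ as possible. Uniform acyclicity and finite dimensionality make $f_\#$ local.

For each vertex $x$ choose $q(x)\in Z$ with $d(x,fq(x))\le d(x,fZ)+1$. After ordering the vertices of $X$, we obtain a local chain map $q_\#\colon C_\circ(X)\to\Delta_\circ(Z)$. The same inductive filling gives a local homotopy from $f_\#q_\#$ to the identity.

To get a homotopy $h$ from $q_\#f_\#$ to the identity, let $h\sigma$ be the cone on the cycle $\sigma-q_\#f_\#\sigma-h\partial\sigma$ from the first entry of $\sigma$. Each entry occurring in $h\sigma$ occurs in $\sigma$ or in $q_\#f_\#\tau$ for a face $\tau$ of $\sigma$. Hence $h$ is local. Dualizing, we see that $q^\#$ induces a pro-inverse of $f^\#$.
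\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pairs}]
Choose $f_\#$ for $Z_0$ and restrict it to $Z_1$. Given $r$, for all large $R$ the map $f^\#\bar P$ induces a morphism of short exact sequences
\[
\xymatrix@C-10pt{
0\ar[r]& C_{n-\circ}(Y_1^R,Y_0^R)\ar[r]\ar[d]& C_{n-\circ}(X,Y_0^R)\ar[r]\ar[d]& C_{n-\circ}(X,Y_1^R)\ar[r]\ar[d]&0\\
0\ar[r]& B_r^\circ(Z_0,Z_1)\ar[r]& B_r^\circ(Z_0)\ar[r]& B_r^\circ(Z_1)\ar[r]&0.}
\]
For a suitable constant $E$, the map $\bar P$ takes chains in $Y_i^{R+E}$ to cochains vanishing on $N_R(K_i)$. Likewise $P$ takes cochains vanishing on $N_{R+E}(K_i)$ to chains in $Y_i^R$, and the homotopies shift these filtrations by at most $E$. So $\bar P$ induces a pro-isomorphism $\bigl(H_{n-k}(X,Y_i^R)\bigr)\to\bigl(H^k_c(N_RK_i)\bigr)$; this is \cite[Thm.~6.7]{KK}. By Lemma~\ref{lem:Compare}, the last two columns induce pro-isomorphisms on homology. The five lemma shows that the first column does too:
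\begin{equation}\label{eqn:ProDuality}
\pro H^D_{n-k}(fZ_1^c,fZ_0^c)\cong\cH^k(Z_0,Z_1).
\end{equation}

The bonding maps of $\bigl(B_r^\circ(Z_0,Z_1)\bigr)$ are onto, since cochains extend by zero. Substituting \eqref{eqn:ProDuality} into \eqref{eqn:Milnor} gives the required exact sequence. The map $\Phi$ is built from morphisms of short exact sequences, so it respects the long sequences.

Parts (1) and~(2) now follow from Lemma~\ref{lem:Gray}. In~(3), the long exact cohomology sequence shows that all three coarse cohomologies are countable. By~(1), the maps $\Phi$ identify that exact sequence with \eqref{eqn:Cech}.
\end{proof}

\begin{rem}\label{rem:HST}
Suppose $Z_1\subseteq Z_0$ are finite dimensional, uniformly acyclic metric simplicial complexes and the inclusion is a coarse embedding. Apply Lemma~\ref{lem:Compare} to the identity of $Z_0$, choosing the chain map to carry $\Delta_\circ(Z_1)$ into $C_\circ(Z_1)$. The five lemma and \eqref{eqn:Milnor} identify the coarse cohomology sequence of the pair with its compactly supported cohomology sequence, whose terms are countable. Thus Theorem~\ref{thm:Pairs}(3) recovers \cite[Thms.~1.1 and~1.2]{HST}.
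\end{rem}

\section{Coarse cohomology of groups}\label{sec:Groups}

Let $G$ be a countable group with a proper left-invariant metric, and put $\Lambda=\Z G$. Then $\Delta_\circ(G)$ is the standard free resolution of $\Z$. Each $\Delta^r_k(G)$ is finitely generated over $\Lambda$, and $B_r^\circ(G)=\Hom_\Lambda(\Delta^r_\circ(G),\Lambda)$. This gives the known identification $HX^*(G)=H^*(G;\Lambda)$; compare \cite{Mar}. In particular, $HX^*(G)$ is countable if $G$ is of type $FP$.

\begin{lem}\label{lem:Star}
Let $0\to\Omega\to F_m\to\cdots\to F_0\to\Z\to0$ be exact, with each $F_j$ a finitely generated free $\Lambda$--module. Then $\cH^j(G)$ is stable for $j<m$. The sequence $\cH^m(G)$ is semistable if and only if the following holds.
\begin{itemize}
\item[$(*)$] There is a finitely generated submodule $\Omega_0\subseteq\Omega$ such that every homomorphism $F_m\to\Lambda$ vanishing on $\Omega_0$ vanishes on $\Omega$.
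\end{itemize}
Property \textup{(N)} implies $(*)$.
\end{lem}

\begin{proof}
Extend to a countable free resolution $F$. Exhaust $F$ by subcomplexes $F(r)$ that are spanned by finitely many basis elements in each degree and agree with $F$ through degree $m$. The homotopy equivalences between $F$ and $\Delta_\circ(G)$, and their homotopies, carry each stage into some stage in any finite range of degrees. So $\cH^j(G)$ is pro-isomorphic to $\bigl(H^j\Hom_\Lambda(F(r),\Lambda)\bigr)_r$.

This sequence is constant for $j<m$. For $j=m$ it is the descending chain of annihilators of the modules $\partial F(r)_{m+1}$, taken modulo a fixed subgroup. Such a chain is semistable exactly when it is eventually constant, which is $(*)$.

Finally, a homomorphism $F_m\to\Lambda$ is a column vector, and vanishing on $\Omega$ is a system of linear equations in its entries.
\end{proof}

\begin{lem}\label{lem:Admissible}
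A countable group $G$ has \textup{(N)} if $\Z G$ embeds in a division ring. It also has \textup{(N)} if there is an integer $\ell$ such that the $\ell^2$--kernel of every finite matrix over $\Z G$ has von Neumann dimension in $\frac1\ell\Z$. Locally indicable groups and finitely generated linear groups are admissible.
\end{lem}

\begin{proof}
Over a division ring, finitely many of the equations span the rest. In the second case, choose a finite subsystem whose space of $\ell^2$--solutions has least dimension. Adding any equation leaves this dimension, and hence this space, unchanged.

Locally indicable groups satisfy the strong Atiyah conjecture \cite{JZLA}, which gives the second condition with $\ell=1$. Finitely generated linear groups are virtually residually $p$ \cite[Thm.~4.7]{Weh}.
\end{proof}

\section{Finite cuts in the complement of an orbit}\label{sec:Cuts}

This section supplies a substitute for the Loop Theorem, which is not available in coarse $PD(3)$ spaces. As in Scott's proof of coherence for $3$--manifold groups \cite{Sco}, the finiteness ultimately comes from Grushko's theorem.

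\subsection{Almost invariant functions}

Two functions are \emph{almost equal} if they agree off a finite set. A group $S$ acts on functions $\phi$ with domain $S$ by $(s\phi)(g)=\phi(gs)$. Call $\phi$ \emph{almost invariant} if each $s\phi$ is almost equal to $\phi$. Call it \emph{trivial on} a subgroup $T$ if it is almost equal to a $T$--invariant function.

We use the Almost Stability Theorem of Dicks--Dunwoody \cite[Thm.~III.8.5]{DD}. It says that the almost equality class of an almost invariant function on $S$ is the vertex set of an $S$--tree with finite edge stabilizers.

\begin{lem}\label{lem:Access}
Let $S$ be finitely generated and torsion free. Let $\cT_1,\cT_2,\dots$ be families of subgroups such that each member of $\cT_{i+1}$ lies in a member of $\cT_i$. Let $A_i$ be the set of almost invariant functions $S\to\Z$ that are trivial on every member of $\cT_i$. Then the chain $A_1\subseteq A_2\subseteq\cdots$ is eventually constant.
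\end{lem}

\begin{proof}
Suppose not. After passing to a subsequence, choose $\phi_m\in A_{m+1}\setminus A_m$. Let $\Gamma_m$ be the tree given by $(\phi_1,\dots,\phi_m)\colon S\to\Z^m$. Its edge stabilizers are trivial. A subgroup fixes a vertex of $\Gamma_m$ exactly when $\phi_1,\dots,\phi_m$ are all trivial on it. So every subgroup elliptic in $\Gamma_{m+1}$ is elliptic in $\Gamma_m$, while some member of $\cT_{m+1}$ is elliptic in $\Gamma_m$ but not in $\Gamma_{m+1}$.

Let $c_m=\sum(2\rk V-1)$, summed over representatives $V$ of the conjugacy classes of nontrivial vertex stabilizers of $\Gamma_m$. By Bass--Serre theory and Grushko's theorem, $c_m$ is a nonnegative integer.

Each nontrivial vertex stabilizer of $\Gamma_{m+1}$ lies in one vertex stabilizer of $\Gamma_m$ and meets the others trivially. The action of $V$ on $\Gamma_{m+1}$ therefore gives $V=F*W_1*\cdots*W_l$, with $F$ free and each $W_j$ a nontrivial vertex stabilizer of $\Gamma_{m+1}$. Every conjugacy class of such stabilizers occurs for some $V$. By Grushko's theorem,
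\[
\sum_j(2\rk W_j-1)=2\rk V-2\rk F-l\le 2\rk V-1,
\]
with equality only if $V=W_1$. Some $V$ is not elliptic in $\Gamma_{m+1}$. Hence $c_{m+1}<c_m$ for every $m$, which is absurd.
\end{proof}

\subsection{Complementary components}

\begin{assumption}\label{ass:Graph}
An infinite, finitely generated, torsion-free group $G$ acts freely on a connected, locally finite simplicial complex $X$. The quotient has infinitely many vertices, and $H_1(X)=H^1_c(X)=0$. We fix a connected, $G$--invariant, cocompact subcomplex $K$, and write $N_R=N_R(K)$ and $Y^R=\overline{X\setminus N_R}$.
\end{assumption}

Any cocompact subcomplex is disjoint from $Y^R$ when $R$ is large.

\begin{lem}\label{lem:Components}
The complex $Y^R$ has finitely many orbits of components. Each component $U$ meets $N_R$ and has finitely generated stabilizer. If $U$ is infinite, then so are $U\cap N_R$ and the stabilizer of $U$.
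\end{lem}

\begin{proof}
Since $H_1(X)=0$ and $N_R$ is connected, the Mayer--Vietoris sequence shows that $\pi_0(N_R\cap Y^R)\to\pi_0(Y^R)$ is a bijection. The complex $N_R\cap Y^R$ is cocompact. So there are finitely many orbits of components, and the stabilizer of $U$ acts freely and cocompactly on the connected complex $U\cap N_R$. It is therefore finitely generated.

Suppose $U\cap N_R$ is finite. Every edge leaving $U$ has an endpoint in this set, so the indicator function of $U$ has finitely supported coboundary. As $H_c^1(X)=0$, this function is almost constant. It vanishes at infinitely many vertices of $N_R$, so $U$ is finite.
\end{proof}

\begin{prop}[Cuts die uniformly]\label{prop:Cuts}
For each $R$ there is $R'\ge R$ with the following property. If $u\in C^0(Y^R)$ and $\delta u$ is finitely supported, then the restriction of $u$ to $Y^{R'}$ is almost equal to a locally constant function.
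\end{prop}

\begin{proof}
The function $u$ is constant on all but finitely many components of $Y^R$, and there are finitely many orbits of components. So it suffices to find $R'$ for functions on a single component $U$. Let $S$ be the stabilizer of $U$, and let $\cT_i$ consist of the stabilizers of the components of $Y^{R+i}$ contained in $U$. By Lemmas \ref{lem:Access} and~\ref{lem:Components}, the associated chain $(A_i)$ is constant from some index $i_0$ on. Put $R'=R+i_0$.

Given $u$ and a vertex $x\in U$, define $\phi_x\colon S\to\Z$ by $\phi_x(g)=u(gx)$. Only finitely many translates of a path in $U$ meet the support of $\delta u$. Hence the functions $\phi_x$ are all almost equal to one another, and they are almost invariant.

Choose $\rho=R+i\ge R'$ so large that $u$ is locally constant on $U\cap Y^\rho$. If $x$ lies in a component of $U\cap Y^\rho$, then $\phi_x$ is invariant under the stabilizer of that component. Thus all the functions $\phi_x$ lie in $A_i=A_{i_0}$.

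Now let $V$ be a component of $U\cap Y^{R'}$, with stabilizer $T$. By the previous paragraph there is a constant $c$ such that, for each vertex $x\in V$, we have $u(tx)=c$ for all but finitely many $t\in T$. Since $T$ acts cocompactly on $V\cap N_\rho$, the function $u-c$ has finite support on $V\cap N_\rho$.

Let $W$ be a component of $V\cap Y^\rho$ on which the constant value of $u$ is not $c$. The nonempty set of vertices of $W\cap N_\rho$ lies in that finite support. So there are finitely many such $W$, and each is finite by Lemma~\ref{lem:Components}. Hence $u$ is almost equal to $c$ on $V$. Since $u$ is constant on all but finitely many $V$, the result follows.
\end{proof}

\section{The finiteness theorems}\label{sec:Finiteness}

Let $n\ge3$, and let $G$ be a nontrivial group of type $FP_{n-2}$. Suppose that $G$ acts freely on a coarse $PD(n)$ space or lies in a $PD(n)$ group $\Pi$. In both cases $G$ is finitely generated and has finite cohomological dimension, so it is torsion free. It is of type $FP$ as soon as a finite index subgroup is. We may therefore assume that $G$ preserves orientation, that is, acts trivially on $H_c^n(X)$ or on $H^n(\Pi;\Z\Pi)$. We may also assume that the action is not cocompact, or that $G$ has infinite index, since otherwise $G$ is of type $FP$.

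\begin{lem}\label{lem:Resolution}
There is a complex $X$ as in Standing Assumptions~\ref{ass:Graph} and a projective resolution $D$ of $\Z$ over $\Lambda$, of length $n$, such that $D_n\to D_{n-1}\to D_{n-2}$ is
\[
C_c^0(X)\xrightarrow{\ \delta\ }C^1_c(X)\xrightarrow{\ \delta\ }C_c^2(X).
\]
Moreover, $G$ has cohomological dimension at most $n-1$.
\end{lem}

\begin{proof}
In the first case, take $X$ to be the given space. The bounded complex $C_c^\circ(X)$ consists of free $\Lambda$--modules, and its only cohomology is $\Z$ in degree $n$. The part above degree $n$ splits off, so the module $D_0$ of $n$--cocycles is projective. Put $D_j=C_c^{n-j}(X)$ for $j\ge1$.

In the second case $\Pi$ is of type $FP_2$. It therefore acts freely and cocompactly on a connected simplicial $2$--complex $X$ with $H_1(X)=0$. Extend $C_\circ(X)$ to a resolution of length $n$ by finitely generated projective $\Z\Pi$--modules. Let $D$ be its $\Z\Pi$--dual, restricted to $G$. In both cases, exactness of $D$ gives $H^1_c(X)=0$.

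The last assertion is Strebel's bound \cite{Str}. To prove it, it suffices to split $D_n\to D_{n-1}$. The graph $G\backslash X^{(1)}$ is infinite, connected, and locally finite. For each ball about a base vertex, all but finitely many vertices lie in infinite components of its complement. So we can choose an embedded ray from each vertex in such a way that each edge lies on finitely many of the rays. Let $\gamma_v$ be the lifted ray starting at a vertex $v\in X$. Then $c\mapsto\bigl(v\mapsto-c(\gamma_v)\bigr)$ is a $\Lambda$--linear left inverse of $\delta\colon C^0_c(X)\to C_c^1(X)$.
\end{proof}

It follows that there is a projective resolution
\[
F\colon\qquad 0\to\Omega\to F_{n-2}\to\cdots\to F_0\to\Z\to0
\]
with each $F_j$ finitely generated and free. We must show that the projective module $\Omega=F_{n-1}$ is finitely generated. Fix mutually inverse chain homotopy equivalences $\psi\colon F\to D$ and $\chi\colon D\to F$.

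\begin{prop}\label{prop:StarFP}
If $(*)$ holds for $\Omega\subseteq F_{n-2}$, then $\Omega$ is finitely generated.
\end{prop}

\begin{proof}
Let $\Omega_0$ be as in $(*)$. The cochains in $\psi(\Omega_0)\subseteq C_c^1(X)$ are supported on finitely many orbits of edges, so they all vanish on some $Y^R$.

Let $\gamma$ be a $1$--cycle in $Y^R$, and write $\gamma=\partial\beta$ in $X$. Define a $\Lambda$--linear map
\[
\lambda\colon F_{n-2}\to\Lambda,\qquad \lambda(y)=\sum_{g\in G}\psi(y)(g\beta)\,g .
\]
For $x\in\Omega$ we have $\lambda(\partial x)=\sum_g\psi(x)(g\gamma)\,g$. So $\lambda$ vanishes on $\Omega_0$, and by $(*)$ it vanishes on $\Omega$. Thus, for every $x\in\Omega$, the cochain $\psi(x)$ vanishes on all $1$--cycles of $Y^R$. Its restriction to $Y^R$ is then $\delta u$ for some $u\in C^0(Y^R)$.

Let $R'$ be given by Proposition~\ref{prop:Cuts}; it does not depend on $x$. There is a finitely supported function $u'$ on $X$ such that $\psi(x)-\delta u'$ lies in the finitely generated module $C_c^1(X,Y^{R'})$.

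Since $F_n=0$, we have $\chi(\delta u')=0$. For the same reason, a homotopy from $\chi\psi$ to the identity gives $h\colon F_{n-2}\to\Omega$ with $x=\chi\psi(x)+h(\partial x)$ for all $x\in\Omega$. Therefore
\[
\Omega=\chi\bigl(C_c^1(X,Y^{R'})\bigr)+h(F_{n-2}),
\]
which is finitely generated.
\end{proof}

\begin{prop}\label{prop:Resp}
If $G$ is residually $p$, then $\Omega$ is finitely generated.
\end{prop}

\begin{proof}
Let $\mathfrak m$ be the kernel of the augmentation $\Lambda\to\F_p$. Its image in $(\Z/p^i)[Q]$ is nilpotent for every finite $p$--quotient $Q$ of $G$. These rings separate the elements of $\Lambda$, so $\bigcap_j\mathfrak m^j=0$. Let $a$ be the rank of $F_{n-2}$, and suppose $G$ has $d$ generators. We first show that $\dim\Omega/\mathfrak m\Omega\le a+d$.

Let $x_1,\dots,x_m\in\Omega$ be independent modulo $\mathfrak m\Omega$. Choose $R$ so that each $\psi(x_j)$ vanishes on $Y^R$. Let $Y$ be the union of the infinite components of $Y^R$. By Lemma~\ref{lem:Components}, the modules $E^j=C^j_c(X,Y)$ are finitely generated free summands of $C_c^j(X)$. The stabilizers $S_1,\dots,S_e$ of representatives of the orbits of components of $Y$ are infinite. So there is a finite $p$--quotient $Q=G/H$ in which their images $\bar S_i$ satisfy $\sum_i1/|\bar S_i|<1$. Put $V=\F_p[Q]$.

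Since $\Omega$ is projective, there is a map $\Omega\to\Lambda^m$ taking the $x_j$ to the standard basis modulo $\mathfrak m$. The resulting matrix is invertible over $V$. Hence the map $V^m\to V\otimes_\Lambda\Omega$ defined by the $x_j$ is injective. The kernel $W$ of the composite $V^m\to V\otimes_\Lambda F_{n-2}$ therefore embeds in $H_{n-1}(G;V)$, and $\dim W\ge(m-a)|Q|$.

The map $\psi$ takes $W$ to cocycles in $V\otimes_\Lambda E^1$, and it induces an isomorphism on $H_{n-1}(G;V)$. So $W$ embeds in
\[
H^1(V\otimes_\Lambda E^\circ)=H^1(H\backslash X,H\backslash Y;\F_p).
\]
Because $H_1(X)=0$, we have $H^1(H\backslash X;\F_p)=H^1(H;\F_p)$, which has dimension at most $d|Q|$. The space $H\backslash Y$ has $\sum_i|Q|/|\bar S_i|<|Q|$ components. The exact sequence of the pair gives $(m-a)|Q|<(d+1)|Q|$, as claimed.

Consequently $\Omega=\Omega_1+\mathfrak m\Omega$ for some finitely generated submodule $\Omega_1$. Iterating gives $\Omega=\Omega_1+\mathfrak m^j\Omega$ for all $j$. Realize $\Omega$ as a summand of a free module. Then $\Omega_1$ involves finitely many coordinates, and every other coordinate of an element of $\Omega$ lies in $\bigcap_j\mathfrak m^j=0$. So $\Omega$ is a retract of a finitely generated free module.
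\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Converse}]
If (1) holds, then $H^*(G;\Lambda)$ is countable. This gives (2), and also (3) by Theorem~\ref{thm:Pairs}. Each of (2) and~(3) implies~(4), by Theorem~\ref{thm:Pairs}(1).

Assume~(4). Then $\pro\widetilde H^D_1(fG^c)$ is semistable. This pro-group is unchanged on passing to a finite index subgroup, so we may make the reductions above. By \eqref{eqn:ProDuality}, the sequence $\cH^{n-2}(G)$ is semistable. Lemma~\ref{lem:Star} and Proposition~\ref{prop:StarFP} now give~(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
After passing to a finite index subgroup, we may assume that $G$ has (N) or is residually $p$. In the first case apply Lemma~\ref{lem:Star} and Proposition~\ref{prop:StarFP}. In the second apply Proposition~\ref{prop:Resp}. The statement about pairs follows from Theorem~\ref{thm:Pairs}(3).
\end{proof}

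\section{Examples}\label{sec:Examples}

\begin{proof}[Proof of Theorem~\ref{thm:Sharp}(1)]
Let $G_0$ be the product of $m$ free groups of rank two. Let $G_1$ be the kernel of the map to $\Z$ sending all the standard generators to $1$. This Stallings--Bieri group is of type $FP_{m-1}$ but not $FP_m$ \cite{Bie}. If $\Sigma$ is a closed surface of genus two, then $G_0$ acts freely on the universal cover of $\Sigma^m\times(S^1)^{n-2m}$, a coarse $PD(n)$ space. Since $G_0$ is bi-orderable, $\Z G_0$ embeds in a division ring by the Malcev--Neumann theorem. So both groups have (N).

Duality holds for $G_0$, which is of type $FP$. By Lemma~\ref{lem:Star}, $\cH^j(G_1)$ is semistable for $j\le m-1$. For $j\ge m$, the group $\limone\cH^j(G_1)$ embeds in $H^{j+1}(G_1;\Z G_1)=0$. So duality holds for $G_1$ as well.

We claim that $H^m(G_1;\Z G_1)$ is uncountable. There is a projective resolution $0\to\Omega\to F_{m-1}\to\cdots$ with the $F_j$ finitely generated and $\Omega$ not finitely generated. Realize $\Omega$ as a summand of a countable free module, with coordinates $\lambda_i$. Infinitely many $\lambda_i$ are nonzero on $\Omega$. Choose $i_1<i_2<\cdots$ and $x_k\in\Omega$ with $\lambda_{i_k}(x_k)\ne0$ and $\lambda_i(x_k)=0$ for $i\ge i_{k+1}$. The functionals $\sum_{k\in J}\lambda_{i_k}$, for $J\subseteq\mathbb N$, are then distinct on $\Omega$. Since $F_{m-1}$ has countable dual, the claim follows.

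The group $G_0$ acts freely and cocompactly on a product $T$ of $m$ trees, which we triangulate. Lemma~\ref{lem:Compare} identifies $\cH^m(G_0)\to\cH^m(G_1)$ with restriction from $H_c^m(T)$ to the neighborhoods of a $G_1$--orbit. This restriction is onto because $\dim T=m$. Also $\cH^{m+1}(G_0)$ is pro-trivial. Hence so is $\cH^{m+1}(G_0,G_1)$, and three consecutive terms of \eqref{eqn:Cech} are
\[
H^m(G_0;\Z G_0)\to H^m(G_1;\Z G_1)\to0 .
\]
The first is countable and the second is not, so the sequence is not exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sharp}(2)]
The lamplighter group $L=(\Z/2)\wr\Z$ is residually $2$. We recall its standard embedding in $\mathrm{Sol}=\R^2\rtimes\R$, where $k\in\R$ acts by $\operatorname{diag}(3^k,3^{-k})$. For a finitely supported $u\colon\Z\to\{0,1\}$ and $k\in\Z$, put
\[
f(u,k)=\Bigl(\sum u(i)3^i,\ \sum u(i)3^{-i},\ k\Bigr).
\]
Then $f(u,k)^{-1}f(u',k')=\bigl(\sum e_i3^i,\sum e_i3^{-i},k'-k\bigr)$, where $e_i=u'(i+k)-u(i+k)$. Each sum is comparable in absolute value to its largest term. So this element is bounded exactly when $(u,k)^{-1}(u',k')$ is, and $f$ is a coarse embedding. The space $\mathrm{Sol}$ is the universal cover of a closed aspherical $3$--manifold.

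Write $L=\langle a,t\rangle$ and $a_i=t^iat^{-i}$. Let $L_r$ be defined by the relations $a^2=1$ and $[a_0,a_i]=1$ for $1\le i\le r$. Condition $(*)$ for $m=1$ would say that, for some $r$, every derivation $L_r\to\Z L$ factors through $L$.

Let $y=(1+a_1)\cdots(1+a_r)$, and define a derivation on the free group by $d(a)=0$ and $d(t)=y$. Since $d(a_{i+1})=(1-a_{i+1})y+t\,d(a_i)$, we have $d(a_i)=0$ for $0\le i\le r$. Thus $d$ is defined on $L_r$. However,
\[
d(a_{r+1}a_0)-d(a_0a_{r+1})=(1-a_0)(1-a_{r+1})y\ne0 ,
\]
so $d$ does not factor through $L$. By Lemma~\ref{lem:Star}, $\cH^1(L)$ is not semistable. By \eqref{eqn:ProDuality} and Theorem~\ref{thm:Pairs}(1), $\Phi$ is not injective in degree two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sharp}(3)]
Write $G=F/K$ with $F$ free of rank $d$, and let $\Gamma$ be the Cayley graph. The augmentation ideal $C_1(\Gamma)/H_1(\Gamma)$ is flat. By Villamayor's criterion \cite[Thm.~4.23]{Lam}, any finite subset of $H_1(\Gamma)$ is fixed pointwise by some $\Lambda$--linear map $\theta\colon C_1(\Gamma)\to H_1(\Gamma)$.

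For each generator $s$, with edge $e_s$, choose $k_s\in K$ representing $-\theta(e_s)$. The endomorphism $s\mapsto k_ss$ of $F$ covers the identity of $G$ and induces $1-\theta$ on $H_1(\Gamma)$. Since $H_1(\Gamma)$ is countable, a diagonal argument gives a sequence $\phi_1,\phi_2,\dots$ of such endomorphisms along which the direct limit of $H_1(\Gamma)$ is zero.

By general position, $\phi_j$ is induced by a smooth embedding of an orientable handlebody $V_j$ of genus $d$ in the interior of another such handlebody $V_{j+1}$. The open $3$--manifold $M=\bigcup V_j$ has a $G$--cover $X$. This cover is an increasing union of spaces homotopy equivalent to $\Gamma$, and it is acyclic by the choice of the $\phi_j$.

By \cite{MN}, $M$ has a complete Riemannian metric of bounded geometry whose injectivity radius tends to infinity at infinity. Choose a bi-Lipschitz triangulation of bounded geometry \cite{Att}, and lift it to $X$. For each $r$, the Riemannian $r$--balls in $X$ centered outside the preimage of some compact set are contractible. The remaining $r$--balls are $G$--translates of subsets of one finite subcomplex, whose reduced homology dies in a larger finite subcomplex. So $X$ is uniformly acyclic. It is a coarse $PD(3)$ space by \cite[Lem.~6.2]{KK}.
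\end{proof}

\section{RFRS groups in dimension three}\label{sec:RFRS}

We recall some facts about residually finite rationally solvable (RFRS) groups from \cite{Kie} and \cite[Chap.~10]{Luc}. The class is closed under subgroups, and its members are torsion free and satisfy the strong Atiyah conjecture. In particular they are admissible. If $G$ is RFRS, then Linnell's ring $\cD(G)\supseteq\Q G$ is a division ring and $b_j^{(2)}(G)=\dim H_j(G;\cD(G))$. Ranks of matrices over $\cD(G)$ are multiplied by the index on restriction to a finite index subgroup.

If an RFRS group splits as $H=K\rtimes\langle t\rangle$, its \emph{Novikov ring} is the twisted Laurent series ring $\Q K((t))$. Both this ring and $\cD(H)$ are subrings of the division ring $\cD(K)((t))$.

We need two theorems of Kielak about a nontrivial, finitely generated RFRS group $G$. First, a square matrix over $\Q G$ that is invertible over $\cD(G)$ becomes invertible over the Novikov ring of some finite index subgroup $H=K\rtimes\langle t\rangle$ \cite[Thm.~5.2]{Kie}. Second, if $b_1^{(2)}(G)=0$, then some finite index subgroup maps onto $\Z$ with finitely generated kernel \cite[Thm.~5.3]{Kie}.

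For two-dimensional groups, the next result is due to Fisher--Linton--S\'anchez-Peralta \cite{FLS}. We include a proof because we also need it in dimension three.

\begin{prop}\label{prop:b2}
Let $G$ be a nontrivial, finitely generated RFRS group all of whose finitely generated subgroups are of type $FP$. Then $b_2^{(2)}(G)=0$.
\end{prop}

\begin{proof}
Let $C$ be a resolution of $\Q$ by finitely generated free $\Q G$--modules. Choose a largest square submatrix of $\partial_2\colon C_2\to C_1$ that is invertible over $\cD(G)$. It becomes invertible over the Novikov ring $\mathcal N$ of a finite index subgroup $H=K\rtimes\langle t\rangle$. Over $\mathcal E=\cD(K)((t))$, the rank of $\partial_2$ equals the size of this invertible block. So the Schur complement of the block is zero, and $\partial_2$ has free cokernel over $\mathcal N$.

As a right $\Q K$--module, $\mathcal N$ is the direct limit of the products $\prod_{i\ge k}t^i\Q K$. The homology of a group of type $FP$ commutes with products and direct limits of coefficients. Hence $H_j(A;\mathcal N)=0$ for $j\ge1$ and every finitely generated $A\le K$. Taking the union over $A$ gives $H_j(K;\mathcal N)=0$ for $j\geq1$. The Wang sequence then gives $H_2(H;\mathcal N)=0$.

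Thus $\mathcal N\otimes_{\Q H}C$ is exact in degree two, and the cokernel of $\partial_2$ is free. Exactness in degree two therefore survives extension of scalars to $\mathcal E$. So $H_2(H;\mathcal E)=0$, and $b_2^{(2)}(G)=b_2^{(2)}(H)/[G:H]=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:PD3}]
Part~(1) is the case $n=3$ of Theorem~\ref{thm:Main}. For the other parts we may pass to a finite index subgroup, and so assume that the group $G$ is nontrivial, RFRS, and orientation preserving. By Theorem~\ref{thm:Main}, all its finitely generated subgroups are of type $FP$. Proposition~\ref{prop:b2} gives $b_2^{(2)}(G)=0$.

In~(2), $G$ has cohomological dimension at most two by Lemma~\ref{lem:Resolution}. A finitely generated RFRS group of dimension at most two with $b_2^{(2)}=0$ is virtually free-by-cyclic \cite{Fis}. Such a group is finitely presented \cite{FH}.

In~(3), Poincar\'e duality gives $b_1^{(2)}(G)=0$. So a finite index subgroup maps onto $\Z$ with finitely generated kernel. This kernel is of type $FP$, hence is a $PD(2)$ group \cite[Thm.~1.19]{Hil02}, and hence is a closed surface group \cite{EM,EL}. The monodromy is induced by a homeomorphism, by the Dehn--Nielsen theorem.
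\end{proof}

\end{document}
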